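# The Multiple Access Channel with Feedback Has No Finite-Letter Capacity Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-user discrete memoryless multiple access channel (MAC) with perfect output feedback. We show that its capacity region has no single-letter formula with bounded auxiliary alphabets, and no such formula on any fixed number of letters. This holds already for the sum capacity of channels with four inputs per sender and ten outputs. The construction uses message-dependent probing: one sender's action carries data and also gives that sender a faint private view of the other sender's input. For a two-parameter family of such channels we determine the leading term of the feedback gain, with matching achievability and converse. This term contains the Gaussian error function, which no finite-letter formula can produce. On the same family, the Cover–Leung scheme obtains a vanishing fraction of the gain, and the basic dependence balance bound overstates it by an unbounded factor.

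## I. Introduction

Ahlswede and Liao [1] found the capacity region of the MAC without feedback, and Gaarder and Wolf [2] showed in 1975 that feedback can enlarge it. Cover and Leung [3] gave a single-letter inner bound, which Willems [4] proved tight when one input is determined by the other input and the output. Ozarow [5] solved the two-user Gaussian channel. Kramer [6] expressed the general region as a limit of multi-letter regions. Bross and Lapidoth [7] and Venkataramanan and Pradhan [8] improved on the Cover–Leung bound by reusing the correlation that feedback creates between the senders. On the converse side, Hekstra and Willems [9] introduced dependence balance bounds, which Tandon and Ulukus [10] developed further. A single-letter formula for the general channel has remained out of reach [11, Ch. 17].

Körner [12] discussed what should count as a single-letter characterization. Agarwal [13] ruled out a class of finite-letter formulas for certain channels with memory, and speculated that memoryless networks also lack them. Li [14] showed that very general capacity regions do have first-order descriptions if the auxiliary alphabets are unbounded. The question is therefore whether a formula with *bounded* auxiliary alphabets exists. To our knowledge it has not been answered for the MAC with feedback.

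In this paper we answer it in the negative. Our construction resembles the probing model of Asnani, Permuter and Weissman [15]. There, an encoder acquires state information through actions that depend on the message, so that the actions also form part of the codeword. For one sender this leads to a single-letter capacity. In our channels the probed state is *the other sender's input*, with the result of the probe returned over the feedback link. Probing then costs no rate, and it leaves the senders with a weak correlation that the receiver cannot yet resolve. They profit from this correlation by sending aligned symbols, each of which discloses a little of it. The best way to spend it takes ever more rounds, and its value solves a differential equation with no elementary solution. The converse uses the option to observe or not to observe each state, which we give to a genie.

Several tools are borrowed. The accounting of dependence is that of [9]. Revealing a small random set of variables to suppress correlations is the pinning method of Montanari [16]. The final form of our genie makes the senders conditionally independent, as in Wyner's common information [17]. The Gaussian isoperimetric function appears in the martingale bounds of Mertens and Zamir [18] and in Bobkov's inequality [19]. Concavity conditions for protocols with unboundedly many rounds appear in Ma and Ishwar [20]. The last step uses a theorem of van den Dries, Macintyre and Marker [21].

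Section II defines the channels and gives their feedback sum capacity to the required order. Section III proves the correlation bound on which the converse rests. Section IV deduces that no finite-letter formula exists. Section V evaluates classical bounds on our channels, and Section VI concludes. Two lemmas are proved in the appendices.

## II. Probing the Other Sender Through Feedback

Logarithms are natural. A *sign* is a random variable with values in $\{-1,1\}$, and it is *fair* if its mean is zero. A sign of mean $x$ has entropy $\ln 2-c(x)$, where

$$c(x)=\tfrac{1+x}{2}\ln(1+x)+\tfrac{1-x}{2}\ln(1-x).$$

We have $x^2/2\le c(x)\le x^2$ and $c''\ge 1$. Hence, for a sign $Y$ and $\sigma$-fields $\mathcal G\subset\mathcal G'$,

$$I(Y;\mathcal G'|\mathcal G)\ \ge\ \tfrac12\,\mathsf E\big(\mathsf E[Y|\mathcal G']-\mathsf E[Y|\mathcal G]\big)^2. \tag{1}$$

Asymptotic statements refer to $\eta\to0$. Implied constants may depend on the fixed parameters $\lambda,m_0,a,\gamma$ introduced below, but never on the block length or the code.

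### A. Problem Setup

The messages $M_1,M_2$ are independent and uniform. A feedback code of length $n$ for a MAC $W$ consists of:

- *Encoders:* in slot $i$, the input of sender $k$ is a function of $M_k$ and the previous outputs.
- *Decoder:* an estimate of $(M_1,M_2)$ from the $n$ outputs.

Achievability is defined with vanishing average error probability. We write $C_{\rm FB}(W)$ for the supremum of the achievable values of $R_1+R_2$.

Fix $\lambda\ge0$ and a small $\eta>0$. In the channel $W_{\eta,\lambda}$, the inputs are pairs of signs, $X_1=(S,U)$ and $X_2=(A,V)$. The output is $(K,Y)$. The *mode* $K$ is independent of the inputs. Given $K$ and the inputs, $Y$ is a sign with mean $g_K$, as in Table I.

**Table I. The channel $W_{\eta,\lambda}$.**

| $K$ | Probability | $g_K$ | Role |
|---|---|---|---|
| 0 | $\theta=\eta^3$ | $\eta SA$ | the action $A$ probes $S$ |
| 1 | $\kappa$ | $\eta U$ | discloses $U$ weakly |
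| 2 | $\kappa$ | $\eta V$ | discloses $V$ weakly |
| 3 | $\mu=\eta^5$ | $A(1+UV)/2$ | rewards $U=V$ |
| 4 | $\nu=2\lambda\eta^7$ | $A(1+S)/2$ | rewards $S=1$ |

Here $\kappa=(1-\theta-\mu-\nu)/2$. Each sender has four inputs, there are ten outputs, and all transition probabilities are polynomials in $(\eta,\lambda)$. We write $\mathcal H_i=(K^{i-1},Y^{i-1})$ for the output history, and put

$$C_0=(1-\mu-\nu)\,c(\eta)+\tfrac{\ln2}{2}(\mu+\nu).$$

### B. Feedback Sum Capacity

**Theorem 1.** *For every $\lambda\ge0$,*

$$C_{\rm FB}(W_{\eta,\lambda})=C_0+\eta^7\,\Lambda(\lambda)\ln2+o(\eta^7),$$

*where*

$$\Lambda(\lambda)=\frac2\pi\,e^{-\pi\lambda^2/4}+\lambda\,\operatorname{erf}\!\Big(\frac{\sqrt\pi}{2}\lambda\Big).$$

*Proof.* Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Define

$$J(m)=2\varphi\Big(\Phi^{-1}\big(\tfrac{1+m}{2}\big)\Big),\qquad J(\pm1)=0.$$

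This function is even and concave, with maximum $J(0)=\sqrt{2/\pi}<1$. On $(-1,1)$ it satisfies $J'(m)=-\Phi^{-1}(\frac{1+m}2)$ and $JJ''=-1$. Setting the derivative to zero gives

$$\max_{|m|\le1}\ \big[J(0)J(m)+\lambda m\big]=\Lambda(\lambda), \tag{2}$$

with the maximum at $m=\operatorname{erf}(\sqrt\pi\lambda/2)$.

For any encoders and any distribution of the messages, the chain rule gives

$$I(M_1,M_2;K^n,Y^n)=nC_0+\frac{\ln2}{2}\sum_{i=1}^n\big(\mu\,\mathsf E[U_iV_i]+\nu\,\mathsf E[S_i]\big)-D, \tag{3}$$

where $D=\sum_i\mathsf E\,c\big(\mathsf E[Y_i|\mathcal H_i,K_i]\big)\ge0$. Indeed, slot $i$ contributes $\mathsf E\,c(g_{K_i})-\mathsf E\,c(\mathsf E[Y_i|\mathcal H_i,K_i])$, and the first term can be read from Table I.

**Achievability.** Over $n$ slots, each sender has finitely many deterministic feedback strategies. Taking these as input symbols produces a memoryless MAC without feedback. By [1], the mutual information of that MAC under any independent inputs is an achievable sum rate. Thus (3), divided by $n$, is achievable for any pair of privately randomized strategies, with $M_k$ standing for the strategy drawn by sender $k$.

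Fix $m_0\in(-1,1)$ and $a\in(|m_0|,1)$, and let $b=(1-a^2)/2$.

- *Probing.* In every slot, $S_i$ is a fresh sign of mean $m_0$ and $A_i$ is a fresh fair sign. Let $j<i$ be the latest slot of mode 0. Sender 1 keeps $S=S_j$ and sender 2 keeps $Z=Y_jA_j$. Both compute $m=\mathsf E[S|\mathcal H_i]$ and $m'=\mathsf E[Z|\mathcal H_i]$.

- *Encoding.* Call slot $i$ *live* if such a $j$ exists and $|m|,|m'|\le a$. In a live slot the senders privately draw signs $U_i$ and $V_i$ with respective means
$$\frac{bJ(m)(S-m)}{1-m^2}\qquad\text{and}\qquad\frac{bJ(m')(Z-m')}{1-m'^2}.$$
Both numbers lie in $[-1,1]$. In other slots, $U_i$ and $V_i$ are fresh fair signs. In all cases $Y_i$ is fair given $(\mathcal H_i,K_i)$, so $D=0$.

- *The posterior.* Just after a probe, $(S,Z)$ has law $\frac14(1+m_0s)(1+\eta sz)$, so $(m,m')=(m_0,\eta m_0)$. Modes 1 and 2 multiply this law by a function of $s$ alone or of $z$ alone. Modes 3 and 4 leave it unchanged, because $A_i$ is fresh and fair. Its odds ratio therefore stays equal to $(1+\eta)^2/(1-\eta)^2$.

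  Write the law as $p_{sz}=\frac14[(1+sm)(1+zm')+szr]$, where $r$ is the covariance. Then
$$r=4(p_{++}p_{--}-p_{+-}p_{-+})=\frac{16\eta\,p_{+-}p_{-+}}{(1-\eta)^2}=\eta(1-m^2)(1-m'^2)+O(\eta^2).$$
Let $\Pi_i=J(m)J(m')$, with $\Pi_i=0$ before the first probe. The quantity $x_i=\mathsf E[U_iV_i|\mathcal H_i]$ is zero outside live slots. In a live slot,
$$x_i=\eta b^2\,\Pi_i\,(1+O(\eta)). \tag{4}$$

- *Analysis of the rate.* In a live slot of mode 1, $m$ moves by $\eta bJ(m)Y_i$ and $m'$ moves by $O(\eta^2)Y_i$. By Taylor's theorem and $JJ''=-1$, the mean change of $\Pi_i$ is $-\frac12\eta^2b^2\Pi_i(1+O(\eta))$. The same holds in mode 2. Mode 0 resets $\Pi$ to $\Pi^*=J(m_0)J(\eta m_0)$. By (4), in every slot,
$$\mathsf E[\Pi_{i+1}-\Pi_i|\mathcal H_i]=\theta(\Pi^*-\Pi_i)-\tfrac\eta2(1+O(\eta))\,x_i .$$
Let $\bar x$ and $\bar\Pi$ be the averages of $\mathsf E x_i$ and $\mathsf E\Pi_i$ over $n\ge\eta^{-4}$ slots. Since $0\le\Pi_i\le1$ and $x_i\ge0$, summation gives
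$$\bar x=2\eta^2\big(\Pi^*-\bar\Pi+O(\eta)\big).$$
In particular $\bar x=O(\eta^2)$. By (4), the expected fraction of live slots is then $O(\eta)$. In all other slots $\Pi_i\le J(a)$, so $\bar\Pi\le J(a)+O(\eta)$.

Substituting in (3), we obtain

$$C_{\rm FB}\ge C_0+\eta^7\ln2\,\big[J(0)J(m_0)+\lambda m_0-J(a)-O(\eta)\big].$$

Choose $m_0$ to attain (2). Then let $\eta\to0$, and afterwards $a\to1$.

**Converse.** Fix $\gamma\in(0,1)$ and put $f(m)=J(\gamma m)/\gamma$. On the closed interval $[-1,1]$, this function is positive, smooth, even and concave, and $ff''=-1$. As $\gamma\to1$, it converges uniformly to $J$.

Take a sequence of codes with vanishing error probability, and let $\bar m=\frac1n\sum_i\mathsf E S_i$. For small $\eta$,

$$\begin{aligned}
n(R_1+R_2)-o(n)&\overset{(a)}\le I(M_1,M_2;K^n,Y^n)\\
&\overset{(b)}\le nC_0+\frac{\ln2}{2}\sum_i\big(\mu\,\mathsf E\operatorname{Cov}(U_i,V_i|\mathcal H_i)+\nu\,\mathsf E S_i\big)\\
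&\overset{(c)}\le nC_0+n\eta^7\ln2\,\big[f(0)f(\bar m)+\lambda\bar m+O(\eta^{1/4})\big].
\end{aligned}\tag{5}$$

The steps are justified as follows.

- (a) is Fano's inequality.
- (b) follows from (3). Let $\bar u_i=\mathsf E[U_i|\mathcal H_i]$ and $\bar v_i=\mathsf E[V_i|\mathcal H_i]$. Modes 1 and 2 give $D\ge\frac{\kappa\eta^2}2\sum_i\mathsf E(\bar u_i^2+\bar v_i^2)\ge\kappa\eta^2\sum_i\mathsf E|\bar u_i\bar v_i|$, and $\kappa\eta^2\ge\mu$.
- (c) is Theorem 2 below.

Bound the bracket by its maximum over $\bar m$. Letting $n\to\infty$, then $\eta\to0$, then $\gamma\to1$, and using (2) completes the proof. ∎

**Note 1 (The role of $\lambda$).** Mode 4 pays sender 1 to bias $S$, whereas a biased $S$ gives less correlation per probe. Varying $\lambda$ traces out this trade-off, and so exposes the whole function $J$ through its Legendre transform.

## III. How Much Correlation Can Probing Provide?

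The scheme above handles one probe at a time. A general code may combine many probes, distill common keys, or pass messages between the senders. We now show that none of this helps at leading order.

**Theorem 2.** *For every feedback code of any length $n$ on $W_{\eta,\lambda}$,*

$$\frac1n\sum_{i=1}^n\mathsf E\operatorname{Cov}(U_i,V_i|\mathcal H_i)\le2\eta^2f(0)f(\bar m)+O(\eta^{9/4}).$$

### A. A Genie That Observes a Fraction of the Inputs

Realize mode 0 with a hidden coin $B_i\sim\mathrm{Bern}(\eta)$. If $B_i=1$, then $Y_i=S_iA_i$. If $B_i=0$, then $Y_i$ is a fresh fair sign.

Let $\sigma=\eta^{3/2}$, and choose

$$t=(t_1,t_2,t_3)\in[\sigma,2\sigma]^3,\qquad 0\le s\le s^*:=1-t_1-t_2-t_3.$$

Each slot receives an independent label $L_i$. It equals $\mathsf S,\mathsf A,\mathsf{SA},\mathsf B$ with probabilities $t_1,t_2,t_3,s$, and equals $\varnothing$ otherwise. Labels matter only in mode 0.

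A genie writes a record of each slot. The record starts with a *header* and continues with three *items*, some of them empty, in the order of Table II. The encoders ignore the genie, so the law of the inputs and outputs does not depend on $(t,s)$.

**Table II. The record of slot $i$.**

| Header | $O_{i,0}$ | $O_{i,1}$ | $O_{i,2}$ |
|---|---|---|---|
| $K_i=1$ | – | $Y_i$ | – |
| $K_i=2$ | – | – | $Y_i$ |
| $K_i=3$ or $4$ | $(Y_i,S_i,U_i,A_i,V_i)$ | – | – |
| $K_i=0$, $L_i=\varnothing$ | $Y_i$ | – | – |
| $K_i=0$, $L_i=\mathsf S$ | $Y_i$ | $S_i$ | – |
| $K_i=0$, $L_i=\mathsf A$ | $Y_i$ | – | $A_i$ |
| $K_i=0$, $L_i=\mathsf{SA}$ | $Y_i$ | $S_i$ | $A_i$ |
| $K_i=0$, $L_i=\mathsf B$, $B_i=1$ | – | $S_i$ | $A_i$ |
| $K_i=0$, $L_i=\mathsf B$, $B_i=0$, and $Y_i$ | – | – | – |

Let $\mathcal F_i$ be the record of the slots before $i$. It determines $\mathcal H_i$. Let $\mathcal F_{i,p}$ be the entire record preceding the item $O_{i,p}$. Each header is independent of the messages and of all earlier slots. The item $O_{i,1}$ is a possibly noisy function of sender 1's input alone, and $O_{i,2}$ is one of sender 2's input alone.

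For $s<s^*$, a superscript $j$ on $\mathsf P$, $\mathsf E$ or $I$ denotes conditioning on $\{K_j=0,L_j=\varnothing\}$. Under $\mathsf P^j$, slot $j$ is a probe about which the genie has added nothing. The label $\mathsf B$ would have added the variable $Q_j$, which equals $(S_j,A_j)$ if $B_j=1$ and is an erasure otherwise.

We use the following *differentiation rule*. Let $\Psi$ be the expectation of a function of the conditional law, given $\mathcal F_i$, of some variables that do not involve the labels. Moving probability from label $\ell$ to label $\ell'$ changes $\Psi$ at the rate

$$\theta\sum_{j<i}\big(\Psi_j^{\ell'}-\Psi_j^{\ell}\big). \tag{6}$$

Here $\Psi_j^\ell$ is the same quantity computed under $\mathsf P^j$, with $\mathcal F_i$ enlarged by what label $\ell$ would have disclosed in slot $j$. To see this, give each slot its own label distribution. Then $\Psi$ is affine in each of these distributions, and (6) is the chain rule.

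The next quantity measures how much one side's disclosures reveal about the *other* side's input in slot $j$:

$$\begin{aligned}
\varepsilon_j=\sum_{i>j}\Big[&I^j(A_j;O_{i,0}|\mathcal F_{i,0})+I^j(A_j;O_{i,1}|\mathcal F_{i,1})+I^j(A_j;O_{i,1}|\mathcal F_{i,1},S_j)\\
&+I^j(S_j;O_{i,2}|\mathcal F_{i,2})+I^j(S_j;O_{i,2}|\mathcal F_{i,2},A_j)\Big].
\end{aligned}\tag{7}$$

By the chain rule, $\varepsilon_j\le5\ln2$. The value of probe $j$ is measured by

$$\Theta_j=\sum_{i>j}\mathsf E^j\operatorname{Cov}\big(\mathsf E[U_i|\mathcal F_i,Q_j],\,\mathsf E[V_i|\mathcal F_i,Q_j]\,\big|\,\mathcal F_i\big).$$

**Lemma 1.** *Uniformly in $s\in[0,1-6\sigma)$, the average of $\frac1n\sum_j\varepsilon_j$ over $t\in[\sigma,2\sigma]^3$ is $O(\eta^{1/2})$.*

**Lemma 2.** *Uniformly in $j$, $t$ and $s<s^*$,*

$$\kappa\eta\,\Theta_j\le f(0)f(\mathsf E S_j)+O\big(\eta+\sqrt{\varepsilon_j}\big).$$

The proofs are in Appendices A and B.

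### B. Proof of Theorem 2

Define $\Gamma(t,s)=\sum_i\mathsf E\operatorname{Cov}(U_i,V_i|\mathcal F_i)$. We examine its two endpoints in $s$ and then its derivative.

*The endpoint $s=0$.* Let $\Xi_i=(K_i,Y_i,L_i)$, and let $G_i$ be the input signs that the genie discloses in slot $i$. Then

$$\begin{aligned}
\sum_i\mathsf E\operatorname{Cov}(U_i,V_i|\mathcal H_i)-\Gamma(t,0)
&\overset{(a)}\le\frac1{\kappa\eta^2}\sum_iI(\mathcal F_i;K_i,Y_i|\mathcal H_i)\\
&\overset{(b)}=\frac1{\kappa\eta^2}\sum_iI(G^{i-1};\Xi_i|\Xi^{i-1})\\
&\overset{(c)}\le\frac1{\kappa\eta^2}\sum_iH(G_i|\Xi_i)\\
&\overset{(d)}\le\frac{n\,(8\theta\sigma+4\mu+4\nu)\ln2}{\kappa\eta^2}=O(n\eta^{5/2}).
\end{aligned}\tag{8}$$

- For (a), the law of total covariance writes the left side as $\sum_i\mathsf E\operatorname{Cov}(\mathsf E[U_i|\mathcal F_i],\mathsf E[V_i|\mathcal F_i]\,|\,\mathcal H_i)$. Bound each covariance by half the sum of the two variances, and apply (1) in modes 1 and 2.
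- (b) holds because the labels are independent of the inputs and outputs.
- (c) follows from $H(\Xi^n)\le H(\Xi^n,G^n)$ after expanding both sides by the chain rule.
- (d) counts the disclosed signs.

*The endpoint $s=s^*$.* No label equals $\varnothing$. Given the earlier record, the likelihood of each slot's record is then a function of $M_1$ times a function of $M_2$. For example, under label $\mathsf S$ it is proportional to $\mathbf 1\{S_i=z\}(1+\eta yzA_i)$, where $y$ and $z$ are the recorded items. The other rows of Table II are checked in the same way. Hence $M_1$ and $M_2$ are independent given $\mathcal F_i$, and $\Gamma(t,s^*)=0$.

*The derivative.* By (6) and the law of total covariance, $-\partial\Gamma/\partial s=\theta\sum_j\Theta_j$. Lemma 2 and the concavity of $f$ give

$$\Gamma(t,0)\le\frac{n\theta}{\kappa\eta}\left[f(0)f(\bar m)+O\Big(\eta+\int_0^{s^*}\frac1n\sum_j\sqrt{\varepsilon_j}\;ds\Big)\right]. \tag{9}$$

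Now average over $t$. By Lemma 1 and Jensen's inequality, the part of the integral with $s<1-6\sigma$ averages to $O(\eta^{1/4})$. The remaining part is $O(\sigma)$, since $\varepsilon_j\le5\ln2$. Finally, $\theta/(\kappa\eta)=2\eta^2(1+O(\eta^3))$. Combining (8) and (9) proves the theorem. ∎

**Note 2 (The observed fraction).** The proof needs $\eta^2\ll\sigma\ll\eta$. The lower bound makes the genie's observations outweigh the dependence between the senders, which is of order $\eta^2$ per probe. The upper bound keeps them from destroying the covariance, which is of order $\eta$ per probe.

## IV. Non-existence of a Finite-Letter Formula

Fix the channel alphabets. By a *finite-letter formula* we mean a description of a set of triples $(W,R_1,R_2)$ built in finitely many steps from the following ingredients:

- Real variables, and probability mass functions on finite product alphabets. The sizes of these alphabets may be arbitrarily large, but they are fixed once the channel alphabets are fixed.
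- Polynomial equations and inequalities, with real coefficients, in the rates, the entries of $W$, the real variables, the probabilities, and the entropies of marginals.
- The connectives "and", "or" and "not", and existential and universal quantifiers over the variables and mass functions.

This covers Markov and factorization constraints, unions and intersections over auxiliary variables, nested maxima and minima, closures and convex hulls. It also covers expressions involving any fixed number of channel uses.

Let $\mathbb R_{\exp}$ be the ordered real field with the exponential function. A set is *definable* in $\mathbb R_{\exp}$ if a first-order formula with real parameters describes it. A function is definable if its graph is. Since $x\ln x$ is definable, every set described by a finite-letter formula is definable.

We use the following result.

**Fact** (van den Dries, Macintyre and Marker [21, Sec. 5]). *The function $x\mapsto\int_0^xe^{-z^2}dz$ on $\mathbb R$ is not definable in $\mathbb R_{\rm an,exp}$, the expansion of $\mathbb R_{\exp}$ by the restricted analytic functions. In particular, it is not definable in $\mathbb R_{\exp}$.*

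**Theorem 3.** *On the class of two-user MACs with four inputs per sender and ten outputs, the function $W\mapsto C_{\rm FB}(W)$ is not definable in $\mathbb R_{\exp}$. Consequently, neither the feedback capacity region nor the feedback sum capacity has a finite-letter formula.*

*Proof.* A finite-letter formula for the region would make $C_{\rm FB}$ definable, by taking the supremum of $R_1+R_2$. So it suffices to prove the first claim.

Suppose that $C_{\rm FB}$ is definable. The entries of $W_{\eta,\lambda}$ are polynomials, and $C_0$ is definable. Hence

$$(\eta,\lambda)\mapsto\frac{C_{\rm FB}(W_{\eta,\lambda})-C_0}{\eta^7\ln2}$$

is definable on the set of parameters that give a channel. A limit as $\eta\downarrow0$ is expressed by a first-order formula. Theorem 1 therefore shows that $\Lambda$ is definable on $[0,\infty)$. So is

$$\lambda\mapsto\frac{\Lambda(\lambda)-\frac2\pi e^{-\pi\lambda^2/4}}{\lambda}=\operatorname{erf}\Big(\frac{\sqrt\pi}2\lambda\Big),\qquad\lambda>0.$$

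Since the error function is odd, it is then definable on $\mathbb R$. This contradicts the Fact. ∎

**Note 3 (Consequences for bounds).** Every finite-letter inner or outer bound fails to be tight on some $W_{\eta,\lambda}$. This includes the inner bounds of [6] at any fixed number of letters. It also includes the bounds of [7]–[10] with auxiliary alphabets of any prescribed size. Repeating input symbols and adding unused outputs extends Theorem 3 to all larger alphabets.

**Note 4 (Scope).** Theorem 3 does not exclude a limit over block lengths, as in [6], or auxiliary alphabets of unbounded size, as in [14]. It makes no claim about whether an algorithm can approximate $C_{\rm FB}$.

## V. Examples

**Example 1 (No feedback).** Apply (3) and step (b) of (5) with $n=1$ and independent inputs. The sum capacity without feedback is at most $C_0+\lambda\eta^7\ln2$. This value is attained by $S=1$ and independent fair $A,U,V$.

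The feedback gain is therefore $(\Lambda(\lambda)-\lambda+o(1))\eta^7$ bits. Its coefficient is positive, as one sees by taking $m$ close to 1 in (2). At $\lambda=0$ the coefficient is $2/\pi$.

**Example 2 (The Cover–Leung bound).** In [3], the inputs are independent given an auxiliary variable $T$, and

$$R_1\le I(X_1;K,Y|X_2,T),\qquad R_2\le I(X_2;K,Y|X_1,T),\qquad R_1+R_2\le I(X_1,X_2;K,Y).$$

The first two bounds add up to

$$I(X_1,X_2;K,Y)-I(T;K,Y)+I(X_1;X_2|K,Y,T).$$

The first term is at most $C_0+O(\eta^5)$. The last is $O(\eta^5)$, since modes 1 and 2 contribute nothing to it. A sum rate of at least $C_0$ thus forces $I(T;K,Y)=O(\eta^5)$. By (1), $\operatorname{Cov}(U,V)=O(\eta^3)$.

Step (b) of (5) now limits the sum rate to $C_0+\lambda\eta^7\ln2+O(\eta^8)$. The scheme obtains only an $O(\eta)$ fraction of the feedback gain.

**Example 3 (Dependence balance).** The basic outer bound of [9] allows any input law with

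$$I(X_1;X_2|T)\le I(X_1;X_2|K,Y,T),$$

and imposes the cut-set inequalities conditioned on $T$. Take $T$ constant. Let $S,A$ be independent fair signs. Independently of them, let $U,V$ be fair with $\mathsf E[UV]=r=\eta^{3/2}/2$. Then

$$I(X_1;X_2|K,Y)-I(X_1;X_2)\ge\theta c(\eta)-2\kappa c(\eta r)\ge0.$$

The two individual rate bounds add up to $I(X_1,X_2;K,Y)$ plus this difference. Hence the outer bound permits the sum rate $C_0+\frac{\ln2}4\eta^{13/2}$. It overstates the feedback gain by a factor of order at least $\eta^{-1/2}$.

## VI. Conclusion

We have established the following for the two-user discrete memoryless MAC with perfect feedback.

- For a family of channels in which one sender probes the other, the leading term of the feedback gain is known exactly and involves the error function.
- The capacity region has no single-letter or finite-letter formula with bounded auxiliary alphabets.

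Three questions remain.

1. Does a finite-letter formula exist when both inputs are binary?
2. Can the feedback sum capacity be approximated to any given accuracy by an algorithm?
3. Is there a useful description of the region as the value of a control problem, extending the role played here by $JJ''=-1$?

## Appendix A. Proof of Lemma 1

Put $\delta=\theta c(\eta)+4(\mu+\nu)\ln2=O(\eta^5)$.

*Step 1: Dependence balance.* Follow $I(M_1;M_2|\mathcal F)$ as the record $\mathcal F$ grows. It starts at zero and is never negative. Headers do not change it. An item $O$ changes it by

$$I(M_2;O|M_1,\mathcal F)-I(M_2;O|\mathcal F)=I(M_1;O|M_2,\mathcal F)-I(M_1;O|\mathcal F).$$

For $O_{i,1}$ this equals $-I(M_2;O|\mathcal F)$, and for $O_{i,2}$ it equals $-I(M_1;O|\mathcal F)$. For $O_{i,0}$ it is at most $I(M_1,M_2;O|\mathcal F)$. Given the header, this last quantity is at most $c(\eta)$ in mode 0 and at most $4\ln2$ in modes 3 and 4. Hence, for all $(t,s)$,

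$$\sum_i\big[I(M_2;O_{i,1}|\mathcal F_{i,1})+I(M_1;O_{i,2}|\mathcal F_{i,2})\big]\le n\delta. \tag{10}$$

*Step 2: Integration along a segment.* Fix $s$. To each of the five terms in (7), attach a change of label and the corresponding direction in $t$.

| Term of (7) | Change of label | Direction | Message behind the new disclosure |
|---|---|---|---|
| first and second | $\varnothing\to\mathsf A$ | $(0,1,0)$ | $M_2$ |
| third | $\mathsf S\to\mathsf{SA}$ | $(-1,0,1)$ | $M_2$ |
| fourth | $\varnothing\to\mathsf S$ | $(1,0,0)$ | $M_1$ |
| fifth | $\mathsf A\to\mathsf{SA}$ | $(0,-1,1)$ | $M_1$ |

Fix one term, with item $O_{i,p}$ and message $M_k$. Write its contribution to $\varepsilon_j$ as

$$\sum_{i>j}\sum_\omega P_t(\omega)\,\iota_{ij\omega}(t).$$

Here $\omega$ ranges over the headers for which the item is nonempty, $P_t(\omega)$ is the probability of that header, and $\iota_{ij\omega}$ is the mutual information conditioned on it.

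Take a segment in the cube $[\sigma,2\sigma]^3$ that starts at $t^0$ and follows the attached direction. By (6), the entropy $H(O_{i,p}|\mathcal F_{i,p},\omega)$ decreases along it at the rate $\theta\sum_{j<i}\iota_{ij\omega}$.

The labels at the end of the segment can be obtained from those at its start by independent random upgrades. Every newly disclosed sign is a function of $M_k$ and earlier outputs. The entropy at the end is therefore at least $H_{t^0}(O_{i,p}|\mathcal F_{i,p},M_k,\omega)$. It follows that

$$\theta\int_{\text{segment}}\sum_{j<i}\iota_{ij\omega}\ \le\ I_{t^0}(M_k;O_{i,p}|\mathcal F_{i,p},\omega). \tag{11}$$

We now insert the weights $P_t(\omega)$ and sum over $i$ and $\omega$.

- If $p\in\{1,2\}$, each weight is one of $\kappa$, $\theta s\eta$, $\theta t_1$, $\theta t_2$, $\theta t_3$. Thus $P_t(\omega)\le2P_{t^0}(\omega)$, and (10) bounds the total by $2n\delta$.
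- If $p=0$, the right side of (11) is at most $c(\eta)$ in mode 0 and $4\ln2$ in modes 3 and 4. The maxima of $P_t(\omega)$ for the four relevant mode-0 headers sum to at most $\theta(1+6\sigma)\le2\theta$. The total is again at most $2n\delta$.

So each term of (7), summed over $j$, has integral at most $2n\delta/\theta$ along any such segment.

*Step 3: Averaging over the cube.* In each direction, the segments filling the cube are indexed by a set of area at most $2\sigma^2$. For the direction $(-1,0,1)$, for instance, use the coordinates $(t_1+t_3,t_2)$. The cube has volume $\sigma^3$. Adding the five terms, the average of $\frac1n\sum_j\varepsilon_j$ is at most

$$\frac{20\,\delta}{\theta\sigma}=O(\eta^{1/2}).\qquad ∎$$

## Appendix B. Proof of Lemma 2

We work under $\mathsf P^j$ and write $S=S_j$, $A=A_j$. For $i>j$, let $\mathsf E_i$ denote conditional expectation given $\mathcal F_i$, and put

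$$\Delta_i=\operatorname{Cov}(S,U_i|\mathcal F_i),\qquad\Delta_i'=\operatorname{Cov}(A,V_i|\mathcal F_i).$$

*Step 1: Reduction to $\sum_i|\Delta_i\Delta_i'|$.* Suppressing the index $i$, define

$$d=\mathsf E_i[U_i|S,A]-\mathsf E_iU_i,\qquad d'=\mathsf E_i[V_i|S,A]-\mathsf E_iV_i,$$

$$u=\mathsf E_i[d|S],\qquad w=\mathsf E_i[d|A],\qquad v=\mathsf E_i[d'|A].$$

For such a sequence $x$, write $\|x\|^2=\sum_{i>j}\mathsf E^jx^2$. The later slots carry at most $2\ln2$ nats about $(S,A)$. Applying (1) in modes 1 and 2 gives

$$\|d\|^2+\|d'\|^2\le\frac3{\kappa\eta^2},\qquad\|w\|^2+\|d-u\|^2+\|d'-v\|^2\le\frac{2\varepsilon_j}{\kappa\eta^2}. \tag{12}$$

The second bound uses the second, third and fifth terms of (7).

Let $\chi=(1+Y_jSA)/2$ and $q=2\eta/(1+\eta)$. Later slots depend on $B_j$ only through $Y_j$. So, given $\mathcal F_i$ and both messages, $B_j=1$ with probability $q\chi$.

Consequently, $\mathsf E_i[U_i|Q_j]-\mathsf E_iU_i$ equals $d$ when $B_j=1$. When $B_j=0$, it equals $-q\mathsf E_i[\chi d]/(1-q\mathsf E_i\chi)$. The same holds for $V_i$ with $d'$. The covariance in the definition of $\Theta_j$ is therefore

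$$q\,\mathsf E_i[\chi dd']+\frac{q^2\,\mathsf E_i[\chi d]\,\mathsf E_i[\chi d']}{1-q\,\mathsf E_i\chi}. \tag{13}$$

By (12), the second term contributes $O(1)$ to $\Theta_j$.

For the first term, let $m=\mathsf E_iS$ and $m'=\mathsf E_iA$. Since $S$ and $A$ are signs, $u=\alpha(S-m)$ and $v=\beta(A-m')$ for some $\mathcal F_i$-measurable $\alpha,\beta$. Then $Su=\alpha(1-mS)$ and $Av=\beta(1-m'A)$. Also $\mathsf E_i[Su]=\Delta_i$ and $\mathsf E_i[Av]=\Delta_i'$. Hence

$$\mathsf E_i[SAuv]=\Delta_i\Delta_i'+mm'\,\mathsf E_i[uv],$$

which gives

$$2\mathsf E_i[\chi uv]\le|\Delta_i\Delta_i'|+2|\mathsf E_i[uv]|.$$

We also have

$$\mathsf E_i[uv]=\mathsf E_i[wv]-\mathsf E_i[(d-u)v],\qquad dd'-uv=(d-u)d'+u(d'-v).$$

Sum over $i$ and use Cauchy–Schwarz, together with $\|u\|\le\|d\|$, $\|v\|\le\|d'\|$ and (12). This yields

$$\sum_{i>j}2\mathsf E^j[\chi dd']\le\sum_{i>j}\mathsf E^j|\Delta_i\Delta_i'|+\frac{8\sqrt{6\varepsilon_j}}{\kappa\eta^2}.$$

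Since $q/2\le\eta$, (13) now gives

$$\kappa\eta\,\Theta_j\le\kappa\eta^2\sum_{i>j}\mathsf E^j|\Delta_i\Delta_i'|+O\big(\eta+\sqrt{\varepsilon_j}\big). \tag{14}$$

*Step 2: A potential for one probe.* Follow the posterior means $(m,m')$ of $(S,A)$ item by item, starting at the end of slot $j$. They are martingales, and headers do not change them.

Suppose that an item changes them by $(\xi,\xi')$. Given the preceding record, the mean change of $f(m)f(m')$ is

$$\begin{aligned}
&f(m')\,\mathsf E[f(m+\xi)-f(m)]+f(m)\,\mathsf E[f(m'+\xi')-f(m')]\\
&\quad+\mathsf E\big[(f(m+\xi)-f(m))(f(m'+\xi')-f(m'))\big].
\end{aligned}\tag{15}$$

The first two terms are nonpositive by concavity. The third is $O(\mathsf E|\xi\xi'|)$, because $f$ is Lipschitz.

Summed over all items, $\mathsf E^j\xi^2$ and $\mathsf E^j\xi'^2$ each total at most 1. By (1) and (7), the sum of $\mathsf E^j\xi'^2$ over the items $O_{i,0},O_{i,1}$ is at most $2\varepsilon_j$. So is the sum of $\mathsf E^j\xi^2$ over the items $O_{i,2}$. By Cauchy–Schwarz, the third terms in (15) total $O(\sqrt{\varepsilon_j})$ in expectation.

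In a slot of mode 1, Bayes' rule gives

$$\xi=\frac{\eta\Delta_iY_i}{1+\eta Y_i\,\mathsf E_iU_i}.$$

Thus $|\xi|\le2\eta$, and the conditional variance of $\xi$ is at least $\eta^2\Delta_i^2$. By Taylor's theorem and $f''=-1/f$, the first term of (15) is at most

$$-(1-O(\eta))\,\frac{\eta^2\Delta_i^2f(m')}{2f(m)}.$$

Mode 2 gives the symmetric bound on the second term. Each of these modes has probability $\kappa$, and

$$\frac{\Delta_i^2f(m')}{2f(m)}+\frac{\Delta_i'^2f(m)}{2f(m')}\ge|\Delta_i\Delta_i'|.$$

The potential $f(m)f(m')$ is nonnegative. Its initial expectation is at most $f(0)f(\mathsf E^jS)$, since $f\le f(0)$ and $f$ is concave. Moreover $\mathsf E^jS=\mathsf E S_j$, because $(K_j,L_j)$ is independent of $S_j$. Summing (15) over all items therefore gives

$$(1-O(\eta))\,\kappa\eta^2\sum_{i>j}\mathsf E^j|\Delta_i\Delta_i'|\le f(0)f(\mathsf E S_j)+O\big(\sqrt{\varepsilon_j}\big).$$

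Together with (14), this proves the lemma. ∎
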